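\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\BMO}{{\rm BMO}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title[The converse of Aronson's theorem]{The converse of Aronson's theorem for the general second order differential operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all semigroups on $\R^n$ whose kernels obey two-sided Gaussian bounds. Their generators are exactly the operators
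$$\cL u=h_*^{-1}\dv\big(A\nabla (u/h)\big),$$
where $h$ and $h_*$ lie between positive constants, the symmetric part of the real matrix $A$ is uniformly elliptic, and its skew-symmetric part is in $\BMO$. Bounds for small time, and two-sided bounds for Green's function, are characterized as well. In particular, for a time-independent divergence-free drift $\bb$, the condition $\bb\in\BMO^{-1}$ is necessary, and not only sufficient, for each of the scale-invariant estimates of Nash, Moser, and Aronson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Consider the second order differential operator
\begin{equation}\label{L}
\cL u=\dv(P\nabla u)+\bb\cdot\nabla u+c\,u
\end{equation}
on $\R^n$, with real coefficients which may be distributions. The matrix $P$ is symmetric, since a skew-symmetric part can be moved into $\bb$. We call $P$ \textit{uniformly elliptic} if it is measurable and its eigenvalues lie a.e.\ between two positive constants. The subject of this paper is the estimate
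\begin{equation}\label{gauss}
\kappa^{-1}t^{-n/2}e^{-\kappa|x-y|^2/t}\le p_t(x,y)\le \kappa\,t^{-n/2}e^{-|x-y|^2/(\kappa t)}
\end{equation}
for the kernel $p_t$ of the semigroup $e^{t\cL}$.

Aronson \cite{Ar} proved \eqref{gauss} for uniformly elliptic $P$, with $\bb=0$ and $c=0$. This estimate contains the H\"older continuity theorem of Nash \cite{N} and the parabolic Harnack inequality of Moser \cite{Mo} (see \cite{FS}), as well as the bounds for Green's function of Littman, Stampacchia and Weinberger \cite{LSW}. Many conditions on the lower order terms are known to be sufficient for \eqref{gauss}, either for all $t$ or for small $t$; see \cite{Z}, \cite{KS}, and the references given there.

The case $\dv\bb=0$, $c=0$ has received special attention because of its role in fluid mechanics. Write
\begin{equation}\label{stream}
\bb=\Dv G,\qquad (\Dv G)_j=\sum_{k=1}^n\partial_kG_{jk},
\end{equation}
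with a skew-symmetric matrix field $G$. Osada \cite{O} obtained \eqref{gauss} for bounded $G$. For $G\in\BMO$, that is, for $\bb$ in the space $\BMO^{-1}$ of Koch and Tataru \cite{KT}, H\"older continuity was proved by Friedlander and Vicol \cite{FV}, Harnack's inequality by Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ}, and \eqref{gauss} by Qian and Xi \cite{QX}. How far the assumptions on the drift can be relaxed has been studied by means of counterexamples in particular scales of spaces (\cite{SSSZ}, \cite{AD}).

The same class of drifts appears in the work of Maz'ya and Verbitsky on quadratic forms. They showed in \cite{MV1} that a divergence-free field $\bb$ obeys the \textit{commutator inequality}
\begin{equation}\label{comm}
|\langle\bb,\,u\nabla v-v\nabla u\rangle|\le K\,\|\nabla u\|_2\,\|\nabla v\|_2,\qquad u,v\in C_0^\infty(\R^n),
\end{equation}
if and only if \eqref{stream} holds with $G\in\BMO$. In \cite{MV2} they reduced the accretivity of operators with complex coefficients to inequalities of this type. Thus, at the level of forms, one has criteria which are both necessary and sufficient.

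For heat kernels, such criteria are available for \textit{symmetric} semigroups. There Gaussian bounds are equivalent to volume doubling together with Poincar\'e's inequality (\cite{G}, \cite{SC}), and the spectral theorem allows one to recover the Dirichlet form from the kernel (\cite{GHL}). In the non-symmetric theory, a bound for the skew-symmetric part of the form is one of the hypotheses; see, e.g., \cite{LS}. To the best of our knowledge, it has not been known whether such a bound is necessary.

We prove that it is, and obtain a complete description of the semigroups which obey \eqref{gauss} (Theorem \ref{main}). Nothing is assumed about the generator, not even that it is a differential operator. After multiplication on both sides by suitable positive functions, it turns out to be a coercive, form bounded operator of the kind treated in \cite{MV1}, \cite{MV2}. For divergence-free drifts, it follows that the theorems of \cite{FV}, \cite{SSSZ}, \cite{QX} cannot be improved for time-independent coefficients: each of their scale-invariant conclusions is \textit{equivalent} to \eqref{comm} (Theorem \ref{thm-drift}).

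The difficulty is the following. A Gaussian bound controls the mean displacement of the diffusion at each scale separately. This is information of the type $\bb\in\dot B^{-1}_{\infty,\infty}$, whereas $\BMO^{-1}$ requires square summability over all scales. We obtain the latter from the $T(b)$ argument devised for the Kato square root problem by Hofmann, Lacey and McIntosh \cite{HLM}, and by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. In those papers, and in the extension \cite{EH} to $G\in\BMO$, the boundedness of the form is an assumption. Here the invariant measure of the semigroup provides the energy estimate for the test functions, and the boundedness of the form becomes the conclusion.

The sufficiency part of Theorem \ref{main} is a modest extension of \cite{QX}. We include a proof, by Nash's method, since a weight and lower order terms have to be allowed.

Functions are real-valued unless stated otherwise. We write $\|u\|_{1,2}$ for the norm in $W^{1,2}=W^{1,2}(\R^n)$, and $h\simeq1$ if $h$ is measurable and lies between two positive constants. By $C_b^\infty$ we denote the class of smooth functions which are bounded along with all their derivatives.

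\section{Main results}\label{results}

\subsection{General criterion}

Let $P$ be uniformly elliptic, let $G\in\BMO(\R^n)^{n\times n}$ be skew-symmetric, and let $\bd$, $\dv\bd$ and $c$ be in $L^\infty$. Set
\begin{equation}\label{M}
\cM u=\dv(P\nabla u)+(\Dv G+\bd)\cdot\nabla u+c\,u .
\end{equation}
For $u,v\in C_0^\infty(\R^n)$,
\begin{equation}\label{form}
-\langle\cM u,v\rangle=\int (P-G)\nabla u\cdot\nabla v\,dx-\int(\bd\cdot\nabla u+cu)\,v\,dx .
\end{equation}
By the div-curl lemma \cite{CLMS},
\begin{equation}\label{clms}
\Big|\int G\nabla u\cdot\nabla v\,dx\Big|\le C\,\|G\|_{\BMO}\|\nabla u\|_2\|\nabla v\|_2 .
\end{equation}
Hence \eqref{form} extends to a bounded form on $W^{1,2}$, which is coercive after a multiple of the $L^2$ scalar product is added. For every $\rho\simeq1$ it defines a semigroup on $L^2(\rho\,dx)$ with generator $\rho^{-1}\cM$. If $\rho=hh_*$, where $h,h_*\simeq1$, then conjugation by $h$ gives the generator
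\begin{equation}\label{gen}
\cL u=h_*^{-1}\cM(u/h),\qquad D(\cL)=\{u:\ u/h\in W^{1,2},\ \cM(u/h)\in L^2\}.
\end{equation}

\begin{theorem}\label{main}
Let $(T_t)$ be a strongly continuous semigroup on $L^2(\R^n)$, $n\ge1$.

{\rm (i)} The operators $T_t$ have kernels which obey \eqref{gauss} a.e.\ for every $t>0$ if and only if the generator has the form \eqref{gen}, where $h,h_*\simeq1$,
\[
\cM=\dv(P\nabla\,\cdot)+\Dv G\cdot\nabla,
\]
$P$ is uniformly elliptic, and $G\in\BMO(\R^n)^{n\times n}$ is skew-symmetric.

{\rm (ii)} The operators $T_t$ have kernels which obey \eqref{gauss} a.e.\ for every $t\in(0,1]$ if and only if the generator has the form \eqref{gen}, with $h,h_*,P,G$ as in {\rm (i)}, and $\cM$ given by \eqref{M}, where $\bd,\dv\bd,c\in L^\infty$.

In both statements, the bounds for $h$, $h_*$ and the coefficients can be chosen to depend only on $n$ and $\kappa$. Conversely, $\kappa$ depends only on $n$ and these bounds.
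\end{theorem}

\begin{remark}
In case (i), the operator $\Lambda=-\rho^{-1}\cM$ satisfies the strong sector condition
$|(\Lambda u,v)|^2\le C(\Lambda u,u)(\Lambda v,v)$ in $L^2(\rho\,dx)$. If $T_t1=1$, the proof allows us to take $h=1$. Thus every conservative Markov semigroup with Gaussian bounds comes from a non-symmetric Dirichlet form with domain $W^{1,2}$.
\end{remark}

\subsection{Form boundedness}

The main step is the following proposition, in which only the upper bound is used. Here $d\mu=\rho\,dx$, and the scalar product $(\cdot,\cdot)$ and adjoints refer to $L^2(\mu)$.

\begin{prop}\label{key}
Let $\kappa^{-1}\le\rho\le\kappa$, and let $S_t=e^{-t\Lambda}$ be a strongly continuous semigroup on $L^2(\mu)$, with kernels $q_t$ relative to $\mu$. Suppose that, for all $t>0$,
\begin{gather}
0\le q_t(x,y)\le\kappa\,t^{-n/2}e^{-|x-y|^2/(\kappa t)},\label{H1}\\
1-\kappa t\le S_t1\le1,\qquad 1-\kappa t\le S_t^*1\le1.\label{H2}
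\end{gather}
Suppose also that
\begin{equation}\label{H3}
D(\Lambda)\subset W^{1,2},\qquad \|\nabla u\|_2^2\le\kappa\,(\Lambda u,u),\quad u\in D(\Lambda),
\end{equation}
and that the same is true for $\Lambda^*$. Then $D(\Lambda)$ is dense in $W^{1,2}$, and
\begin{equation}\label{fb}
|(\Lambda u,v)|\le C(n,\kappa)\,\|u\|_{1,2}\|v\|_{1,2},\qquad u\in D(\Lambda),\ v\in W^{1,2}.
\end{equation}
If $S_t1=S_t^*1=1$ for all $t$, then \eqref{fb} holds with $\|\nabla u\|_2\|\nabla v\|_2$ in place of $\|u\|_{1,2}\|v\|_{1,2}$.
\end{prop}

\subsection{Smooth coefficients and Green's function}

Suppose that the coefficients of \eqref{L} are smooth. No conditions at infinity are imposed on $\bb$ and $c$. Let $p_t$ be the minimal heat kernel, i.e., the increasing limit of the Dirichlet heat kernels of balls. Let $\Gamma=\int_0^\infty p_t\,dt$ be Green's function, and $\cL^*$ the formal adjoint of $\cL$.

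\begin{theorem}\label{thm-smooth}
Let $\cL$ be given by \eqref{L}, with smooth real coefficients and uniformly elliptic $P$. The following statements are equivalent.

{\rm (a)} Estimate \eqref{gauss} holds for some $\kappa$ and all $t>0$.

{\rm (b)} There exist smooth solutions $h,h_*\simeq1$ of the equations $\cL h=0$, $\cL^*h_*=0$, and a skew-symmetric $G\in\BMO(\R^n)^{n\times n}$, such that
\begin{equation}\label{J}
\bJ:=hh_*\,\bb+h_*P\nabla h-hP\nabla h_*=\Dv G .
\end{equation}

If $n\ge3$, they are also equivalent to

{\rm (c)} $|x-y|^{n-2}\,\Gamma(x,y)$ lies between two positive constants.
\end{theorem}

For operators without a zero-order term, the criterion is a representation formula for the drift.

\begin{cor}\label{cor-nondiv}
Let $\cL_0=\sum p_{jk}\partial_j\partial_k+\bb\cdot\nabla$ have smooth real coefficients, with $P=(p_{jk})$ uniformly elliptic. Then \eqref{gauss} holds for all $t>0$ if and only if
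\begin{equation}\label{rep}
\bb=\rho^{-1}\Dv(\rho P+G),
\end{equation}
where $\rho\simeq1$ is smooth and $G\in\BMO(\R^n)^{n\times n}$ is skew-symmetric.
\end{cor}

When $\bb=0$, Lemma \ref{bmo} below shows that \eqref{rep} amounts to the existence of a solution $\rho\simeq1$ of the adjoint equation. This agrees with the estimates of Escauriaza \cite{E}.

\subsection{Divergence-free drifts}

If $\dv\bb=0$, a much weaker property than \eqref{gauss} already forces $\bb\in\BMO^{-1}$.

\begin{theorem}\label{thm-drift}
Let $\cL=\dv(P\nabla\,\cdot)+\bb\cdot\nabla$ on $\R^n$, $n\ge2$, where $P,\bb\in C_b^\infty$, $P$ is uniformly elliptic, and $\dv\bb=0$. The following statements are equivalent. In each of them the constant is independent of the points, times, radii and solutions involved.

{\rm (i)} The commutator inequality \eqref{comm} holds.

{\rm (ii)} $\bb=\Dv G$ for some skew-symmetric $G\in\BMO(\R^n)^{n\times n}$.

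{\rm (iii)} Estimate \eqref{gauss} holds for all $t>0$.

{\rm (iv)} Nonnegative solutions of $\partial_tu=\cL u$ in $Z=(t_0-4r^2,t_0)\times B_{2r}(x_0)$ obey
\[
\sup_{(t_0-3r^2,\,t_0-2r^2)\times B_r(x_0)}u\ \le\ \kappa\inf_{(t_0-r^2,\,t_0)\times B_r(x_0)}u .
\]

{\rm (v)} Bounded solutions in $Z$ obey, in $(t_0-r^2,t_0)\times B_r(x_0)$, the estimate
\[
|u(t,x)-u(t',x')|\le\kappa\Big(\frac{|t-t'|^{1/2}+|x-x'|}{r}\Big)^{1/\kappa}\sup_Z|u| .
\]

{\rm (vi)} $\int|x-y|^2p_t(x,y)\,dy\le\kappa t$ for all $x$ and $t>0$.

{\rm (vii)} For all $x$ and $t>0$,
\begin{equation}\label{occ}
\int_0^t\int_{|y-x|\le\kappa\sqrt t}p_s(x,y)\,dy\,ds\ge\frac t\kappa .
\end{equation}

If $n\ge3$, they are also equivalent to

{\rm (viii)} $\Gamma(x,y)\ge\kappa^{-1}|x-y|^{2-n}$ for all $x\ne y$.

The constant in any one of these statements controls the others, with a dependence only on $n$ and the ellipticity constants of $P$.
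\end{theorem}

\begin{remark}
The assumption $\bb\in C_b^\infty$ is only qualitative. A divergence-free distribution belongs to $\BMO^{-1}$ if and only if it is the limit in $D'$ of divergence-free fields in $C_b^\infty$ for which one of (iii)--(viii) holds uniformly, say with $P=I$. Indeed, \eqref{comm} passes to the limit. In the other direction, one truncates and mollifies $G$.
\end{remark}

\begin{remark}
By \cite[Proposition 2.1]{MV2}, statement (i) means that the operator $-\dv(P\nabla\,\cdot)-i\epsilon\,\bb\cdot\nabla$ is accretive on complex-valued test functions for some $\epsilon>0$. So the regularity theory for the real drift $\bb$ is equivalent to accretivity for a small imaginary multiple of $\bb$. It also follows that the drifts with any one of the properties (iii)--(viii) form a linear space, which does not depend on $P$.
\end{remark}

\subsection{Examples}

Let $e_k$ be arbitrary unit vectors in $\R^2$, and set
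\[
g(x)=\epsilon\sum_{k=1}^\infty k^{-1/2}\big(\cos(2^{-k}e_k\cdot x)-1\big),\qquad \bb=(\partial_2g,-\partial_1g).
\]
Then $\bb\in C_b^\infty$, and its norm in the critical space $\dot B^{-1}_{\infty,\infty}$ is $O(\epsilon)$. By almost orthogonality, the mean square oscillation of $g$ over $B_{2^N}(0)$ is of order $\epsilon^2\log N$, so that $g\notin\BMO$. Hence (iii)--(vii) all fail for $\Delta+\bb\cdot\nabla$, however small $\epsilon>0$ is.

The factors in \eqref{gen} cannot be omitted. For every $\rho\simeq1$, the operator $\rho^{-1}\dv(\rho\nabla\,\cdot)$ has Gaussian bounds. Its formal drift $\nabla\log\rho$ need not be in $L^2_{\rm loc}$, and in that case it is not form bounded.

Finally, it is essential that the coefficients do not depend on time. Let $\xi:\R\to\R^n$ be smooth, with $|\xi(t)-\xi(s)|\le|t-s|^{1/2}$. The fundamental solution of $\partial_t-\Delta-\xi'(t)\cdot\nabla$ is a translate of the Gaussian, and obeys \eqref{gauss}. However, a nonzero constant field is not in $\BMO^{-1}$.

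\section{Proof of Proposition \ref{key}}\label{sec-key}

In this section constants depend only on $n$ and $\kappa$.

\subsection{The resolvent}

By \eqref{H2}, $S_t$ is a contraction on $L^2(\mu)$. For $s>0$, set
\[
R_s=(1+s^2\Lambda)^{-1}=\int_0^\infty e^{-\tau}S_{s^2\tau}\,d\tau,\qquad \theta_s=s\Lambda R_s=s^{-1}(1-R_s).
\]
Then $R_s$ is a contraction, and $R_su(x)=\int r_s(x,y)u(y)\,dy$, where by \eqref{H1}
\begin{equation}\label{kernel}
0\le r_s(x,y)\le s^{-n}k\Big(\frac{x-y}s\Big),\qquad\int k(z)(1+|z|)^4dz\le C .
\end{equation}
Moreover, $0\le1-R_s1\le\kappa s^2$. The same statements hold for $R_s^*$. We have
\begin{equation}\label{theta}
\theta_su(x)=\frac1s\int r_s(x,y)\big(u(x)-u(y)\big)dy+\frac{1-R_s1(x)}s\,u(x).
\end{equation}
Since $\|u-u(\cdot-sz)\|_2\le s|z|\,\|\nabla u\|_2$, this gives
\begin{equation}\label{theta-bd}
\|\theta_su\|_2\le C\|u\|_{1,2},\qquad 0<s\le1 .
\end{equation}

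Next, expanding the square, we see that
\begin{equation}\label{sym}
\begin{split}
(u-R_su,u)={}&\frac12\iint r_s(x,y)\big(u(x)-u(y)\big)^2dy\,d\mu(x)\\
&+\frac12\int(2-R_s1-R_s^*1)\,u^2d\mu .
\end{split}
\end{equation}
The right-hand side is at most $Cs^2\|u\|_{1,2}^2$. If $f=R_su$, then $u-f=s^2\Lambda f$, and by \eqref{H3}
\[
\kappa^{-1}\|\nabla f\|_2^2\le(\Lambda f,f)\le(\Lambda f,u)=s^{-2}(u-R_su,u).
\]
Consequently,
\begin{equation}\label{energy}
\|R_su\|_{1,2}\le C\|u\|_{1,2}.
\end{equation}
No bound for the form of $\Lambda$ was needed here. It follows that, for $u\in W^{1,2}$,
\begin{equation}\label{weak}
R_su\to u\quad\text{weakly in }W^{1,2}\text{ as }s\to0 .
\end{equation}
In particular, $D(\Lambda)$ is dense in $W^{1,2}$.

We will prove the square function estimate
\begin{equation}\label{square}
\int_0^\infty\|\theta_su\|_2^2\,\frac{ds}s\le C\|u\|_{1,2}^2,\qquad u\in W^{1,2}.
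\end{equation}
The range $s\ge1$ is trivial, because $\|\theta_su\|_2\le Cs^{-1}\|u\|_2$. For $s\le1$ we follow the scheme of \cite{HLM}, \cite{AHLMT}.

\subsection{Reduction to the mean displacement}

Let $m_Q$ denote the mean over a cube $Q$, and $\ell(Q)$ its side length. Set $E_sF(x)=m_Q(F)$, where $Q$ is the dyadic cube containing $x$ with $\ell(Q)/2<s\le\ell(Q)$. Define
\[
\gamma_s(x)=\frac1s\int r_s(x,y)(x-y)\,dy,\qquad\text{so that }|\gamma_s|\le C .
\]
We claim that
\begin{equation}\label{principal}
\int_0^1\|\theta_su-\gamma_s\cdot E_s\nabla u\|_2^2\,\frac{ds}s\le C\|u\|_{1,2}^2 .
\end{equation}

We first prove this with $\Phi_s=e^{s^2\Delta}$ in place of $E_s$. By \eqref{kernel}, \eqref{theta} and Schwarz's inequality, $|\theta_su-\gamma_s\cdot\Phi_s\nabla u|^2(x)$ is at most
\[
\frac C{s^2}\int k(z)\,\big|u(x)-u(x-sz)-sz\cdot\Phi_s\nabla u(x)\big|^2dz+Cs^2u(x)^2 .
\]
The Fourier multiplier which occurs here satisfies
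\[
\big|1-e^{-isz\cdot\xi}-is\,z\cdot\xi\,e^{-s^2|\xi|^2}\big|\le C(1+|z|)^2\min(s^2|\xi|^2,1).
\]
The required bound follows from Plancherel's theorem and \eqref{kernel}.

To pass to $E_s$, we use the standard estimate
\begin{equation}\label{dyadic}
\int_0^\infty\|(\Phi_s-E_s)F\|_2^2\,\frac{ds}s\le C\|F\|_2^2,
\end{equation}
whose proof we recall. Take a cut-off function in $Q$ which equals $1$ outside the boundary layer of width $\delta\ell(Q)$. Integration by parts gives, for $0<\delta\le1$,
\begin{equation}\label{mean}
|m_Q(\nabla g)|\le\frac C{\delta\,\ell(Q)}\,m_Q(g^2)^{1/2}+C\delta^{1/2}\,m_Q(|\nabla g|^2)^{1/2}.
\end{equation}
If $\widehat F$ is supported in $\{\lambda\le|\xi|\le2\lambda\}$, then
\[
\|(\Phi_s-E_s)F\|_2\le C\min\big(s\lambda,(s\lambda)^{-1/3}\big)\|F\|_2 .
\]
For $s\lambda\le1$ this follows from Poincar\'e's inequality. For $s\lambda>1$, apply \eqref{mean} to the components of $\nabla\Delta^{-1}F$, with $\delta=(s\lambda)^{-2/3}$. Summation over dyadic $\lambda$ by Schur's lemma yields \eqref{dyadic}, and hence \eqref{principal}.

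By \eqref{principal} and the dyadic Carleson embedding theorem, \eqref{square} will follow from the estimate
\begin{equation}\label{carleson}
\iint_{\widehat Q}|\gamma_s(x)|^2\,\frac{dx\,ds}s\le C|Q|,\qquad\widehat Q=Q\times(0,\ell(Q)],
\end{equation}
for all dyadic cubes $Q$ with $\ell(Q)\le1$.

\subsection{The Carleson measure estimate}

Fix such a cube $Q$, with center $x_Q$ and side $\ell$, and a unit vector $e$. Choose $\varphi\in C_0^\infty(2Q)$ so that $\varphi(x)=e\cdot(x-x_Q)$ on $Q$ and $\|\varphi\|_{1,2}^2\le C|Q|$. Let $f=R_{\epsilon\ell}\varphi$, where $0<\epsilon<1$. By \eqref{energy} and \eqref{theta-bd},
\begin{equation}\label{test}
\|f\|_{1,2}^2\le C_0|Q|,\quad\|f-\varphi\|_2\le C\epsilon\ell\,|Q|^{1/2},\quad\|\Lambda f\|_2\le\frac{C|Q|^{1/2}}{\epsilon\ell},
\end{equation}
with constants independent of $\epsilon$. Inequality \eqref{mean}, with $g=f-\varphi$ and $\delta=\epsilon^{2/3}$, gives $|m_Q(\nabla f)-e|\le C\epsilon^{1/3}$. We fix $\epsilon$ so that $e\cdot m_Q(\nabla f)\ge3/4$.

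Since $\theta_sf=sR_s\Lambda f$, we have $\int_0^\ell\|\theta_sf\|_2^2\,ds/s\le C|Q|$. Together with \eqref{principal} and \eqref{test}, this yields
\begin{equation}\label{tested}
\iint_{\widehat Q}|\gamma_s\cdot E_s\nabla f|^2\,\frac{dx\,ds}s\le C|Q| .
\end{equation}

Remove from $Q$ the maximal dyadic subcubes $Q'$ with $e\cdot m_{Q'}(\nabla f)<1/2$, and call the remaining set $U$. Then
\[
\tfrac14|Q|\le\int_Q\big(e\cdot\nabla f-\tfrac12\big)dx\le\int_U|\nabla f|\,dx\le(C_0|Q|\,|U|)^{1/2}.
\]
Hence $|U|\ge2\eta|Q|$, where $\eta=1/(32C_0)$. Let $M=(C_0/\eta)^{1/2}$. The dyadic subcubes with $|m_{Q'}(\nabla f)|>M$ cover a set of measure at most $\eta|Q|$. Thus the maximal dyadic subcubes $Q_j$ which have one of these two properties satisfy
\begin{equation}\label{packing}
\sum_j|Q_j|\le(1-\eta)|Q| .
\end{equation}
On $\widehat Q\setminus\bigcup_j\widehat Q_j$ we have $e\cdot E_s\nabla f\ge1/2$ and $|E_s\nabla f|\le M$.

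Set $\gamma_s^e=\gamma_s$ at the points where $\big|\gamma_s-|\gamma_s|e\big|\le|\gamma_s|/(4M)$, and $\gamma_s^e=0$ elsewhere. Then $|\gamma^e_s|\le4|\gamma_s\cdot E_s\nabla f|$ on $\widehat Q\setminus\bigcup_j\widehat Q_j$. For $\sigma>0$, the quantity
\[
N_\sigma=\sup_{\ell(Q)\le1}\frac1{|Q|}\iint_{\widehat Q\cap\{s>\sigma\}}|\gamma_s^e|^2\,\frac{dx\,ds}s
\]
is finite, since $\gamma_s$ is bounded. By \eqref{tested} and \eqref{packing}, $N_\sigma\le C+(1-\eta)N_\sigma$. Therefore $N_\sigma\le C/\eta$. Let $\sigma\to0$, and sum over a finite $1/(4M)$-net of vectors $e$ in the unit sphere. This proves \eqref{carleson}, and hence \eqref{square}.

\subsection{Conclusion}

The hypotheses are symmetric in $\Lambda$ and $\Lambda^*$, so \eqref{square} holds for $\theta_s^*$ as well. Let $u\in D(\Lambda)$. Then $\Lambda R_su$ tends to $\Lambda u$ as $s\to0$, and to $0$ as $s\to\infty$. Since $\frac d{ds}\Lambda R_s=-2s^{-1}\theta_s^2$,
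\[
(\Lambda u,v)=2\int_0^\infty(\theta_su,\theta_s^*v)\,\frac{ds}s .
\]
Now \eqref{fb} follows from Schwarz's inequality.

If $S_t1=S_t^*1=1$, the hypotheses are preserved, with the same $\kappa$, when $q_t(x,y)$ and $\rho(x)$ are replaced by $\lambda^nq_{\lambda^2t}(\lambda x,\lambda y)$ and $\rho(\lambda x)$. Hence
\[
|(\Lambda u,v)|\le C\big(\|\nabla u\|_2+\lambda^{-1}\|u\|_2\big)\big(\|\nabla v\|_2+\lambda^{-1}\|v\|_2\big)
\]
for every $\lambda>0$. It remains to let $\lambda\to\infty$.\qed

\section{Gaussian estimates}\label{sec-gauss}

We first show that \eqref{occ} improves itself to a Gaussian upper bound. The iteration of exit times in the proof is classical; see \cite{Ba}.

\begin{lemma}\label{upper}
Let $p_t$ be the minimal heat kernel of a locally elliptic operator on $\R^n$ with smooth real coefficients and no zero-order term. Suppose that $p_t\le\kappa t^{-n/2}$ and \eqref{occ} hold for all $x$ and $0<t\le1$. Then $\int p_t(x,y)\,dy=1$, and
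\[
p_t(x,y)\le Ct^{-n/2}e^{-|x-y|^2/(Ct)},\qquad0<t\le1,
\]
where $C=C(n,\kappa)$.
\end{lemma}

\begin{proof}
Let $X$ be the associated diffusion started at $x$, and let $\tau(r)$ be its exit time from $B_r(x)$. Fix $t\le1$ and put $a=\kappa\sqrt t$. The shells $\{y:\big||y-x|-3ja\big|\le a\}$, $j\ge1$, are disjoint. By the strong Markov property and \eqref{occ}, the expected time spent in the $j$-th shell before time $2t$ is at least $\kappa^{-1}t\,\mathbb P_x(\tau(3ja)\le t)$. Summing over $j\le N$, we obtain
\[
N\,\mathbb P_x\big(\tau(3Na)\le t\big)\le2\kappa .
\]
Hence there is $C_1$ such that $\mathbb P_x(\tau(C_1\sqrt\sigma)\le\sigma)\le1/2$ for all $x$ and $\sigma\le1$. It follows that
\[
\mathbb E_x\,e^{-\tau(C_1\sqrt\sigma)/\sigma}\le\tfrac12(1+e^{-1})<1 .
\]
To leave $B_r(x)$, the path has to make at least $\lfloor r/(C_1\sqrt\sigma)\rfloor$ successive exits from balls of radius $C_1\sqrt\sigma$. Therefore, for some $\beta>0$,
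\[
\mathbb P_x(\tau(r)\le t)\le C\exp\big(t/\sigma-\beta r/\sqrt\sigma\big).
\]
If $r\ge2t/\beta$, we take $\sqrt\sigma=2t/(\beta r)$. Otherwise $r^2/t$ is bounded. In both cases,
\begin{equation}\label{tail}
\mathbb P_x(\tau(r)\le t)\le Ce^{-r^2/(Ct)},\qquad r>0,\ 0<t\le1 .
\end{equation}
In particular, $X$ does not explode.

For the pointwise bound we may assume $r=|x-y|\ge\sqrt t$. Let $t_j=2^{-j}t$ and $r_j=\alpha2^{-j/4}r$, where $\alpha$ is chosen so that $\sum_{j\ge1}r_j=r/2$. Set
\[
\omega_j=\sup\{p_{t_j}(z,y):\ |z-x|\le r_1+\dots+r_j\},\qquad\omega_0=p_t(x,y).
\]
The semigroup property and \eqref{tail} give
\[
\omega_{j-1}\le\omega_j+Ct_j^{-n/2}\exp\big(-2^{j/2}r^2/(Ct)\big).
\]
Since the coefficients are smooth, $p_s(z,y)\to0$ as $s\to0$, locally uniformly in $z\ne y$. Thus $\omega_j\to0$, and summation over $j$ completes the proof.
\end{proof}

\begin{prop}\label{suff}
Let $\cM$ be as in \eqref{M}, and $\rho\simeq1$. Then the semigroup $S_t$ generated by $\rho^{-1}\cM$ has kernels $q_t$, relative to $d\mu=\rho\,dx$, which obey \eqref{gauss} for $0<t\le1$. If $\bd=0$ and $c=0$, this is true for all $t>0$. The constant depends only on $n$, the bounds for $P$, $\rho$, $\bd$, $\dv\bd$, $c$, and $\|G\|_{\BMO}$.
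\end{prop}

\begin{proof}
The second assertion follows from the first by dilation. For the first, we adapt the arguments of \cite{N} and \cite{FS}.

\textit{Step 1. Regularization.} Truncate the entries of $G$ at the levels $\pm N$, and mollify $\rho$ and all the coefficients at scale $1/N$. The new data are in $C_b^\infty$, obey the same bounds up to an absolute factor, and converge in $L^2_{\rm loc}$. Let $S^N_t$ be the corresponding semigroups. For large $\lambda$ and $f\in L^2$, the functions $(\lambda-\rho_N^{-1}\cM_N)^{-1}f$ are bounded in $W^{1,2}$. Testing the equation with $v\in C_0^\infty$, we see that they converge weakly to $(\lambda-\rho^{-1}\cM)^{-1}f$.

Thus, for $f,g\in L^2$, the functions $t\mapsto\int g\,S^N_tf\,dx$ are uniformly $O(e^{Ct})$, and their Laplace transforms converge. Hence they converge weak-$*$ in $L^\infty(0,1)$ to the continuous function $\int g\,S_tf\,dx$. Taking $f,g\ge0$, we see that uniform Gaussian bounds pass to the limit.

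So we may assume that the data are in $C_b^\infty$. Classical estimates, with constants which we do not use, then justify the calculations below. A bounded zero-order term changes the kernel by a factor between $e^{-Ct}$ and $e^{Ct}$, and we may also assume $c=0$.

\textit{Step 2. The upper bound.} The semigroup and its adjoint have norms at most $e^{Ct}$ on $L^1(\mu)$, and $-\langle\cM u,u\rangle\ge C^{-1}\|\nabla u\|_2^2-C\|u\|_2^2$. As usual, Nash's inequality $\|u\|_2^{2+4/n}\le C\|\nabla u\|_2^2\|u\|_1^{4/n}$ then gives
\begin{equation}\label{nash}
q_t(x,y)\le Ct^{-n/2},\qquad0<t\le1,
\end{equation}
with $C$ independent of $G$.

Take $x=0$. The function $q=q_t(0,\cdot)$ satisfies $\int q\,d\mu=1$, and
\begin{equation}\label{forward}
\rho\,\partial_tq=\dv\big((P+G)\nabla q\big)-\dv(q\,\bd).
\end{equation}
A constant skew-symmetric matrix can be subtracted from $G$ without changing this equation. Let
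\[
M(t)=\int|y|\,q\,d\mu,\qquad I(t)=\int\frac{|\nabla q|^2}q\,dy,\qquad H(t)=-\int q\log q\,d\mu-\frac n2\log t,
\]
and $D=2+\sup_{0<t\le1}M(t)/\sqrt t<\infty$. By \eqref{nash}, $H\ge-C$. By Jensen's inequality,
\[
-\int q\log q\,d\mu\le1+\log\int e^{-|y|/M(t)}d\mu,
\]
so that $H\le C\log D$. Equation \eqref{forward} gives
\[
H'+\frac n{2t}=\int\frac{P\nabla q\cdot\nabla q}q\,dy+\int q\dv\bd\,dy\ge C^{-1}I-C .
\]
Multiplying by $\sqrt t$ and integrating by parts, we deduce
\begin{equation}\label{fisher}
\int_0^tI^{1/2}ds\le\int_0^t\big(s^{-1/2}+s^{1/2}I\big)ds\le C\sqrt t\,\log D .
\end{equation}

Let $G_t$ be the mean of $G$ over $B_{\sqrt t}(0)$, and $w(y)=1+|y|/\sqrt t$. By H\"older's inequality, \eqref{nash}, and the John--Nirenberg inequality,
\[
\int|G-G_t|^2q\,dy\le\Big(\int\frac{|G-G_t|^{2n+4}}{w^{n+1}}\,q\,dy\Big)^{\frac1{n+2}}\Big(\int wq\,dy\Big)^{\frac{n+1}{n+2}}\le CD .
\]
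Testing \eqref{forward} with $|y|$, we now obtain $M'\le C+CD^{1/2}I^{1/2}$. By \eqref{fisher}, $D\le CD^{1/2}\log D$, and so $D\le C$. The origin plays no special role, and hence
\begin{equation}\label{moment}
\int|x-y|\,q_t(x,y)\,d\mu(y)\le C\sqrt t,\qquad x\in\R^n,\ 0<t\le1 .
\end{equation}
This implies \eqref{occ} for $t\le1$, and the upper bound follows from Lemma \ref{upper}.

\textit{Step 3. The lower bound.} Let $|x|\le1$ and $q=q_t(x,\cdot)$. Let $\phi$ be the multiple of $e^{-|y|^2}$ for which $d\nu=\phi\,d\mu$ is a probability measure, and set $g(t)=\int\log q\,d\nu$. We test \eqref{forward} with $\phi/q$. Using the bound $\int|G-G_1|^2|\nabla\phi|^2\phi^{-1}dy\le C$, and then Poincar\'e's inequality for the Gaussian measure, we get
\[
g'\ge C^{-1}\int|\nabla\log q|^2\phi\,dy-C\ge C^{-1}\int(\log q-g)^2d\nu-C .
\]
For $\frac14\le t\le\frac12$, estimates \eqref{nash} and \eqref{moment} show that $q\ge C^{-1}$ on a set of $\nu$-measure at least $C^{-1}$. Thus on this interval $g'\ge-C$, and $g'\ge C^{-1}g^2$ whenever $g\le-C_2$, where $C_2$ is a large constant. If $g(\frac12)<-C_2-C$, then $g<-C_2$ on the whole interval, and integration of $(-1/g)'\ge C^{-1}$ gives $g(\frac12)\ge-4C$. In either case $g(\frac12)$ is bounded from below.

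The operator $\cM^*$ is of the same type as $\cM$, so the same bound holds for $q_{1/2}(\cdot,y)$, $|y|\le1$. By Jensen's inequality,
\[
q_1(x,y)\ge C^{-1}\int q_{1/2}(x,z)\,q_{1/2}(z,y)\,d\nu(z)\ge C^{-1}.
\]
Rescaling from time $t\le1$ to time $1$ does not increase the bounds for the coefficients. Hence $q_t(x,y)\ge C^{-1}t^{-n/2}$ whenever $|x-y|\le\sqrt t\le1$. For general $x,y$, apply the semigroup property along a chain of $N$ balls of radius $\frac14\sqrt{t/N}$, with $N=\lceil1+4|x-y|^2/t\rceil$. This gives $q_t(x,y)\ge C^{-N}t^{-n/2}$, which is the lower bound in \eqref{gauss}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

The semigroup generated by \eqref{gen} has kernel $h(x)q_t(x,y)h_*(y)$. Hence the sufficiency in both (i) and (ii) follows from Proposition \ref{suff}. We prove the necessity. The operators $T_t$, and their adjoints $T_t^*$ in $L^2(dx)$, act on $L^\infty$ through their kernels.

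\textit{Step 1. The functions $h$ and $h_*$.} In case (i), the functions $T_t1$, $t>0$, lie between two fixed positive constants. Their weak-$*$ closed convex hull is compact, and it is invariant under the commuting weak-$*$ continuous operators $T_t$. The Markov--Kakutani theorem gives $h\simeq1$ with $T_th=h$ for all $t$. In the same way we find $h_*\simeq1$ with $T_t^*h_*=h_*$. In this case we put $\omega=0$.

In case (ii), the semigroup property extends the upper bound to all $t>0$, with an additional factor $Ce^{(\omega-1)t}$ for some $\omega\ge1$. Set
\[
h=\int_0^\infty e^{-\omega t}\,T_t1\,dt,\qquad h_*=\int_0^\infty e^{-\omega t}\,T_t^*1\,dt .
\]
Then $h,h_*\simeq1$, and
\[
0\le h-e^{-\omega t}T_th=\int_0^te^{-\omega\tau}T_\tau1\,d\tau\le Ct .
\]
The analogous inequality holds for $h_*$.

In both cases let $\rho=hh_*$, $d\mu=\rho\,dx$, and
\[
S_tf=e^{-t\Lambda}f=e^{-\omega t}h^{-1}T_t(hf).
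\]
The adjoint in $L^2(\mu)$ is $S_t^*f=e^{-\omega t}h_*^{-1}T_t^*(h_*f)$. Thus \eqref{H1} and \eqref{H2} hold with a new constant, and in case (i) we have $S_t1=S_t^*1=1$.

\textit{Step 2. The form.} Identity \eqref{sym} also holds for $S_t$. Combining it with the lower bound in \eqref{gauss}, we have, for $t\le1$ and $u\in L^2$,
\[
\frac{(u-S_tu,u)}t\ge C^{-1}t^{-1-n/2}\iint e^{-\kappa|x-y|^2/t}\big(u(x)-u(y)\big)^2dx\,dy .
\]
By Plancherel's theorem and Fatou's lemma, the lower limit of the right-hand side as $t\to0$ is at least $C^{-1}\int|\xi|^2|\widehat u|^2d\xi$. This proves \eqref{H3} for both $\Lambda$ and $\Lambda^*$.

By Proposition \ref{key}, $(\Lambda u,v)$ extends to a bounded form $a(u,v)$ on $W^{1,2}$, with $a(u,u)\ge C^{-1}\|\nabla u\|_2^2$. In case (i), $|a(u,v)|\le C\|\nabla u\|_2\|\nabla v\|_2$. The operator associated with $a$ in $L^2(\mu)$ is an accretive extension of $\Lambda$, and so it equals $\Lambda$.

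\textit{Step 3. The coefficients.} Let $u,v\in C_0^\infty$. By \eqref{weak},
\begin{equation}\label{limit}
-a(u,v)=-\lim_{s\to0}a(R_su,v)=\lim_{s\to0}s^{-2}(R_su-u,v).
\end{equation}
Taylor's formula and \eqref{kernel} give, uniformly in $x$,
\[
s^{-2}\rho\,(R_su-u)={\rm trace}\,(P_s\nabla^2u)+\bb_s\cdot\nabla u+c_su+O(s),
\]
where $\bb_s=-\rho\gamma_s/s$, $c_s=\rho\,(R_s1-1)/s^2$, and
\[
P_s(x)=\frac{\rho(x)}{2s^2}\int r_s(x,y)\,(y-x)\otimes(y-x)\,dy .
\]
The functions $c_s$ and $P_s$ are uniformly bounded. The lower bound in \eqref{gauss} gives $r_s(x,y)\ge C^{-1}s^{-n}$ for $|x-y|\le s\le1$, so that $P_s\ge C^{-1}I$.

Along a sequence $s\to0$, we have $P_s\to P$ and $c_s\to c_0$ weak-$*$ in $L^\infty$. Here $P$ is uniformly elliptic, and $c_0=0$ in case (i). Taking $u=x_j$ near the support of $v$ in \eqref{limit}, we see that $\bb_s$ converges in $D'$ to some $\bb_0$. With $\bb=\bb_0-\Dv P$, we obtain
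\[
-a(u,v)=\langle\dv(P\nabla u)+\bb\cdot\nabla u+c_0u,\,v\rangle .
\]

Now let $v=1$ near the support of $u$. On that support, $R_s^*v-v=R_s^*1-1+O(s^4)$. Hence \eqref{limit} gives $|\langle\bb,\nabla u\rangle+\int c_0u\,dx|\le C\|u\|_1$, and the left-hand side vanishes in case (i). Therefore $\dv\bb\in L^\infty$, and $\dv\bb=0$ in case (i).

Finally, the form $\langle\bb\cdot\nabla u,v\rangle$ obeys the same type of bound as $a$. Let $B$ be a ball with center $x_B$, and $v\in C_0^\infty(B)$. Take for $u$ the $j$-th component of $x-x_B$, multiplied by a standard cut-off function which equals $1$ on $B$ and is supported in $2B$. Then
\begin{equation}\label{local}
|\langle b_j,v\rangle|\le K\,|B|^{1/2}\|\nabla v\|_2,\qquad v\in C_0^\infty(B),\quad j=1,\dots,n,
\end{equation}
with $K=K(n,\kappa)$. This holds for all balls in case (i), and for balls of radius at most $1$ in case (ii). By Lemma \ref{bmo} below, $\bb=\Dv G+\bd$, where $G\in\BMO$ is skew-symmetric, $\bd$ and $\dv\bd=\dv\bb$ are bounded, and $\bd=0$ in case (i).

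Thus $\omega-\Lambda=\rho^{-1}\cM$, where $\cM$ is given by \eqref{M} with $c=c_0+\omega\rho$. The generator of $T_t$ is $h(\omega-\Lambda)h^{-1}$, which is \eqref{gen}.\qed

\section{Proofs of Theorems \ref{thm-smooth} and \ref{thm-drift}}\label{sec-cons}

We will use the following observation twice. Let $n\ge3$, and suppose that $p_t\le Ct^{-n/2}$ for all $t$ and $\Gamma(x,y)\ge C^{-1}|x-y|^{2-n}$. Then, for $N\ge1$ and $r>0$,
\begin{equation}\label{green}
\int_0^{Nr^2}\!\!\int_{B_r(x)}p_s(x,y)\,dy\,ds\ge C^{-1}r^2-CN^{1-n/2}r^2 .
\end{equation}
Fixing a large $N$, we obtain \eqref{occ} for all $t>0$.

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
Let $h,h_*$ be positive smooth solutions of $\cL h=0$ and $\cL^*h_*=0$, and let $\rho=hh_*$. A direct calculation gives
\begin{equation}\label{doob}
\begin{gathered}
\cM u:=h_*\cL(hu)=\dv(\rho P\nabla u)+\bJ\cdot\nabla u,\\
\dv\bJ=h_*\cL h-h\cL^*h_*=0 .
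\end{gathered}
\end{equation}
The minimal heat kernel of $\rho^{-1}\cM$, relative to $d\mu=\rho\,dx$, is $p_t(x,y)/(h(x)h_*(y))$, since this relation holds for the Dirichlet problem in each ball.

(a)$\Rightarrow$(b). For $\varphi\in C_0^\infty$, passing to the limit from balls gives
\[
T_t\varphi-\varphi=\int_0^tT_s\cL\varphi\,ds,
\]
and similarly for the adjoint. Hence $T_t$ is strongly continuous, and its generator agrees with $\cL$ on $C_0^\infty$. Let $h,h_*$ be the invariant functions constructed in Sec.~\ref{sec-main}. Integrating the preceding identity against $h_*$, we get $\int h_*\cL\varphi\,dx=0$. So $\cL^*h_*=0$, and likewise $\cL h=0$. Both functions are smooth by elliptic regularity. On $C_0^\infty$, the operator \eqref{doob} coincides with the operator $\cM$ given by Theorem \ref{main}(i). Comparing coefficients, we obtain $\bJ=\Dv G$.

(b)$\Rightarrow$(a). The form of $\cM$ is bounded on $W^{1,2}$, and $C_0^\infty$ is dense in that space. By C\'ea's lemma, the Dirichlet resolvents of $\rho^{-1}\cM$ in expanding balls converge to the resolvent defined by the form. Hence the semigroup of Proposition \ref{suff} is the minimal one, and (a) follows.

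(a)$\Rightarrow$(c). Integrate \eqref{gauss} in $t$.

(c)$\Rightarrow$(b). Let $|y_j|\to\infty$. Subsequences of $|y_j|^{n-2}\Gamma(\cdot,y_j)$ and $|y_j|^{n-2}\Gamma(y_j,\cdot)$ converge locally to smooth solutions $h,h_*\simeq1$. Let $S_t$ be the minimal semigroup of $\rho^{-1}\cM$. Its adjoint in $L^2(\mu)$ is obtained by replacing $\bJ$ with $-\bJ$. Both semigroups are sub-Markovian. As above, they are strongly continuous, and their generators are given by the differential expressions on $C_0^\infty$.

Since $\dv\bJ=0$, Nash's bound \eqref{nash} holds for all $t>0$ in every ball, with a uniform constant, and hence in $\R^n$. The Dirichlet solutions of $u-\rho^{-1}\cM u=f$ in balls obey $C^{-1}\|\nabla u\|_2^2+(u,u)\le(f,u)$. In the weak limit this gives \eqref{H3}, and the same argument applies to the adjoint.

By (c) and \eqref{green}, both kernels satisfy \eqref{occ} for all $t$. Lemma \ref{upper}, applied after dilation, gives \eqref{H1} and $S_t1=S_t^*1=1$. By Proposition \ref{key},
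\[
|\langle\bJ\cdot\nabla u,v\rangle|\le C\|\nabla u\|_2\|\nabla v\|_2,\qquad u,v\in C_0^\infty .
\]
Thus $\bJ$ satisfies \eqref{local} for all balls, and (b) follows from Lemma \ref{bmo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-nondiv}]
The operator $\cL_0$ has the form \eqref{L}, with drift $\bb-\Dv P$ and $c=0$. For $h=1$ and $h_*=\rho$, we have $\bJ=\rho\bb-\Dv(\rho P)$ and $\cL_0^*\rho=-\dv\bJ$. Hence \eqref{rep} is statement (b) of Theorem \ref{thm-smooth} with $h=1$.

It remains to show that $h$ in (b) is necessarily constant. The function $f=1/h-\inf(1/h)$ is a bounded nonnegative solution of $\cM f=0$. The diffusion generated by $\rho^{-1}\cM$ does not explode, by Lemma \ref{upper}, and so $S_tf=f$. The Gaussian bounds give $q_{t/C}(x',\cdot)\le Cq_t(x,\cdot)$ for $t\ge|x-x'|^2$. Consequently, $f(x')\le Cf(x)$ for all $x,x'$. Since $\inf f=0$, we conclude that $f=0$.
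\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-drift}]
Since $\dv\bb=0$, we have
\[
\langle\bb,u\nabla v-v\nabla u\rangle=-2\langle\bb\cdot\nabla u,v\rangle .
\]
So (i) implies \eqref{local} for all balls, and (ii) follows from Lemma \ref{bmo}. Proposition \ref{suff} gives (ii)$\Rightarrow$(iii). The implications (iii)$\Rightarrow$(iv)$\Rightarrow$(v) are classical. Their proofs in \cite{FS}, \cite{Mo} use only the kernel bounds, the maximum principle, and the fact that constants are solutions. See also \cite{SSSZ} for (ii)$\Rightarrow$(iv).

Suppose that (v) holds. Take a smooth $f$, $0\le f\le1$, which vanishes on $B_{2r}(x_0)$ and equals $1$ outside $B_{3r}(x_0)$. Let $u=e^{t\cL}f$ for $t>0$, and $u=0$ for $t\le0$. Then $u$ is a solution in $\R\times B_{2r}(x_0)$. Applying (v) with $t_0=r^2/2$ and $t'=0$, we find $\delta=\delta(\kappa)>0$ such that $u(s,x_0)\le1/2$ for $s\le\delta r^2$. For these $s$, we have $\int_{B_{3r}(x_0)}p_s(x_0,y)\,dy\ge1/2$. This proves (vii).

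Clearly (iii) implies (vi), and also (viii) when $n\ge3$. Statement (vi) implies (vii) by Chebyshev's inequality. Nash's bound $p_t\le Ct^{-n/2}$ holds for all $t>0$, with $C$ independent of $\bb$. Hence (viii) implies (vii) by \eqref{green}.

Finally, suppose that (vii) holds. Lemma \ref{upper} and dilation give \eqref{H1} for $S_t=e^{t\cL}$, with $\rho=1$. Since $\bb$ is bounded and divergence-free, $S_t1=S_t^*1=1$, and \eqref{H3} holds for both $-\cL$ and $-\cL^*$. Proposition \ref{key} gives $|\langle\cL u,v\rangle|\le C\|\nabla u\|_2\|\nabla v\|_2$. Subtracting the principal part, we obtain (i). Each of these steps is quantitative.
\end{proof}

\section{{\rm BMO} estimates}\label{sec-bmo}

The following lemma is essentially due to Maz'ya and Verbitsky \cite{MV1}. We include a proof of the version used above.

\begin{lemma}\label{bmo}
Suppose that $\bb\in D'(\R^n)^n$ satisfies \eqref{local} for all balls of radius at most $R$, and that $\dv\bb\in L^\infty$. Then $\bb=\Dv G+\bd$, where $G$ is skew-symmetric, and
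\[
\|G\|_{\BMO}\le C(n)K,\qquad\|\bd\|_\infty\le C(n)\big(K/R+R\,\|\dv\bb\|_\infty\big).
\]
If \eqref{local} holds for all balls and $\dv\bb=0$, then one can take $\bd=0$.
\end{lemma}

\begin{proof}
By dilation we may assume $R=1$. Let $\mathcal N$ be the fundamental solution of $\Delta$, multiplied by a cut-off function in $C_0^\infty(B_{1/4}(0))$ which equals $1$ near the origin. Then $\Delta\mathcal N=\delta_0-\psi$, where $\psi\in C_0^\infty(B_{1/4}(0))$. Set
\[
G_{jk}=\partial_k\mathcal N*b_j-\partial_j\mathcal N*b_k,\qquad\bd=\psi*\bb+\nabla\mathcal N*\dv\bb .
\]
Then $\bb=\Dv G+\bd$. The bound for $\bd$ follows from \eqref{local}, since $\nabla\mathcal N\in L^1$.

Let $B$ be a ball of radius $r\le1/4$, which we may center at the origin. Let $g\in C_0^\infty(B)$, with $\|g\|_2\le|B|^{-1/2}$. The function $v=\partial_k\mathcal N*g$ is supported in $B_{1/2}(0)$, and
\[
\|\nabla v\|_2+r^{-1}\|v\|_{L^2(4B)}\le C|B|^{-1/2}.
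\]
For $r=1/4$, \eqref{local} gives $|\langle b_j,v\rangle|\le CK$. By duality, $\partial_k\mathcal N*b_j$ has $L^2$ norm at most $CK$ on every ball of radius $1/4$. This controls its mean oscillation over all larger balls.

If $r<1/4$ and $\int g\,dx=0$, then in addition
\[
|v(x)|+|x|\,|\nabla v(x)|\le Cr|x|^{-n},\qquad|x|\ge2r .
\]
Using a dyadic partition of unity, write $v=\sum_{i\ge0}v_i$, where $v_i$ is supported in $2^{i+2}B\cap B_{1/2}(0)$ and $|2^iB|^{1/2}\|\nabla v_i\|_2\le C2^{-i}$. By \eqref{local}, again $|\langle b_j,v\rangle|\le CK$. Hence $\|\partial_k\mathcal N*b_j\|_{\BMO}\le CK$, which gives the bound for $G$.

For the last assertion, let $R\to\infty$. The fields $\bd$ tend to zero uniformly. The matrices $G$, normalized to have mean zero on the unit ball, are bounded in $\BMO$. A subsequence therefore converges weakly in $L^2_{\rm loc}$ to a skew-symmetric $G\in\BMO$ with $\Dv G=\bb$.
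\end{proof}

\begin{thebibliography}{AHLMT}

\bibitem[AD]{AD} D. Albritton and H. Dong, \emph{Regularity properties of passive scalars with rough divergence-free drifts}, Arch. Ration. Mech. Anal. \textbf{247} (2023), Paper No. 75.

\bibitem[Ar]{Ar} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. \textbf{73} (1967), 890--896.

\bibitem[AHLMT]{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, and Ph. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. \textbf{156} (2002), 633--654.

\bibitem[Ba]{Ba} M. T. Barlow, \emph{Diffusions on fractals}, Lecture Notes in Math. \textbf{1690}, Springer, 1998, 1--121.

\bibitem[CLMS]{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

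\bibitem[E]{E} L. Escauriaza, \emph{Bounds for the fundamental solution of elliptic and parabolic equations in nondivergence form}, Comm. Partial Differential Equations \textbf{25} (2000), 821--845.

\bibitem[EH]{EH} L. Escauriaza and S. Hofmann, \emph{Kato square root problem with unbounded leading coefficients}, Proc. Amer. Math. Soc. \textbf{146} (2018), 5295--5310.

\bibitem[FS]{FS} E. B. Fabes and D. W. Stroock, \emph{A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash}, Arch. Rational Mech. Anal. \textbf{96} (1986), 327--338.

\bibitem[FV]{FV} S. Friedlander and V. Vicol, \emph{Global well-posedness for an advection-diffusion equation arising in magneto-geostrophic dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 283--301.

\bibitem[G]{G} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. \textbf{182} (1991), 55--87.

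\bibitem[GHL]{GHL} A. Grigor'yan, J. Hu, and K.-S. Lau, \emph{Heat kernels on metric measure spaces and an application to semilinear elliptic equations}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2065--2095.

\bibitem[HLM]{HLM} S. Hofmann, M. Lacey, and A. McIntosh, \emph{The solution of the Kato problem for divergence form elliptic operators with Gaussian heat kernel bounds}, Ann. of Math. \textbf{156} (2002), 623--631.

\bibitem[KS]{KS} D. Kinzebulatov and Yu. A. Sem\"enov, \emph{Heat kernel bounds for parabolic equations with singular (form-bounded) vector fields}, Math. Ann. \textbf{384} (2022), 1883--1929.

\bibitem[KT]{KT} H. Koch and D. Tataru, \emph{Well-posedness for the Navier--Stokes equations}, Adv. Math. \textbf{157} (2001), 22--35.

\bibitem[LS]{LS} J. Lierl and L. Saloff-Coste, \emph{Parabolic Harnack inequality for time-dependent non-symmetric Dirichlet forms}, J. Math. Pures Appl. \textbf{140} (2020), 1--66.

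\bibitem[LSW]{LSW} W. Littman, G. Stampacchia, and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 43--77.

\bibitem[MV1]{MV1} V. G. Maz'ya and I. E. Verbitsky, \emph{Form boundedness of the general second-order differential operator}, Comm. Pure Appl. Math. \textbf{59} (2006), 1286--1329.

\bibitem[MV2]{MV2} V. G. Maz'ya and I. E. Verbitsky, \emph{Accretivity of the general second order linear differential operator}, arXiv:1804.10326.

\bibitem[Mo]{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. \textbf{17} (1964), 101--134.

\bibitem[N]{N} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem[O]{O} H. Osada, \emph{Diffusion processes with generators of generalized divergence form}, J. Math. Kyoto Univ. \textbf{27} (1987), 597--619.

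\bibitem[QX]{QX} Z. Qian and G. Xi, \emph{Parabolic equations with singular divergence-free drift vector fields}, J. London Math. Soc. \textbf{100} (2019), 17--40.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), no. 2, 27--38.

\bibitem[SSSZ]{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak, and A. Zlato\v s, \emph{On divergence-free drifts}, J. Differential Equations \textbf{252} (2012), 505--540.

\bibitem[Z]{Z} Q. S. Zhang, \emph{Gaussian bounds for the fundamental solutions of $\nabla(A\nabla u)+B\nabla u-u_t=0$}, Manuscripta Math. \textbf{93} (1997), 381--390.

\end{thebibliography}

\end{document}
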